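\documentclass[10pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\hgt}{ht}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Absolutely continuous convolutions of Cantor measures in independent bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ and $\nu$ be Bernoulli measures in multiplicatively independent
integer bases, with $\dim\mu+\dim\nu>1$. We prove that $\mu*\nu$ is absolutely
continuous, and that it remains so when $\nu$ is scaled by any non-zero
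algebraic number. In particular, the sum of the middle-third and middle-half
Cantor sets has positive Lebesgue measure. We also show that the corresponding
projections of $\mu\times\nu$ conserve dimension. Absolute continuity can fail
for a residual set of scalings, and the proof is arithmetic. Its first part
uses linear forms in logarithms and the subspace theorem to show that
resonances between the two bases occur at very few scales. Its second part
removes these scales by an entropy argument.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the passage from dimension to absolute continuity for
projections of fractal measures. We treat the example from which much of the
subject grew, the product of measures invariant under $\times p$ and
$\times q$.

Furstenberg conjectured that if $\log p/\log q$ is irrational and
$X,Y\subseteq[0,1]$ are closed sets invariant under $\times p$ and $\times q$
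modulo one, then $\dim(X+Y)=\min\{1,\dim X+\dim Y\}$. This was proved for
self-similar sets by Peres and Shmerkin \cite{PS}. The analogue for Cantor
measures is due to Nazarov, Peres and Shmerkin \cite{NPS}, and the general case,
for sets and measures, to Hochman and Shmerkin \cite{HS}. Hochman's theory of
fractal distributions \cite{Ho} explains these results through the dynamics of
magnification, and Wu \cite{Wu2} has since shown that in the plane an ergodic
distribution of this kind loses dimension in at most countably many directions.
These arguments average over scales. They cannot detect what happens on a set
of scales of density zero, and such a set is enough to make a measure singular.
The problems of deciding when projections are absolutely continuous, and when
they conserve dimension in prescribed directions, are raised in
\cite[Section 1.9]{Ho}.

We settle both for products of Bernoulli measures of total dimension greater
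than one, in every algebraic direction other than the axes. The rest of the
introduction contains the statements, the earlier work and a description of the
method.

\subsection{Standing notation}

Throughout, $p,q\geq2$ are integers with $\log p/\log q\notin\mathbb{Q}$. A
\emph{Bernoulli measure in base $p$} is the law of $\sum_{i\geq1}D_ip^{-i}$,
where the $D_i$ are independent with a common law $\alpha$ on
$\{0,\ldots,p-1\}$. Its dimension is $H(\alpha)/\log p$, where $H$ is Shannon
entropy, and its support is a \emph{missing-digit set}. We write $S_r\nu$ for
the image of $\nu$ under $x\mapsto rx$. Thus $\mu*S_r\nu$ is the image of
$\mu\times\nu$ under $\pi_r(x,y)=x+ry$.

The distance from $x$ to $\Z$ is $\|x\|$. The height of a positive rational
$A/B$ in lowest terms is $\hgt(A/B)=\max\{A,B\}$. The positive constants $c,C$,
and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, may depend on
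$p,q,r$, on the digit laws, and on parameters that have been fixed. They never
depend on scales or frequencies.

\subsection{Convolutions in independent bases}

Let $\mu,\nu$ be Bernoulli measures in bases $p,q$ with $\dim\mu+\dim\nu>1$. By
Marstrand's theorem $\mu*S_r\nu$ is absolutely continuous for almost every $r$,
and Shmerkin and Solomyak \cite{ShSo} showed that the exceptions form a set of
dimension zero. Exceptions do exist. For the natural measures on the
middle-third set $C_{1/3}$ and the middle-half set $C_{1/4}$, the convolution is
singular for a dense $G_\delta$ set of $r$ \cite{NPS}. The case $r=1$ is decided
by neither result. The method of \cite{ShSo} needs power decay of the Fourier
transform, which for $r=1$ is tied to the open problem of showing that a
positive proportion of the base-$p$ digits of $q^n$ are non-zero.

Absolute continuity of prescribed convolutions was recently obtained by Algom,
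Rodriguez Hertz and Wang \cite{ARW} when one factor comes from a non-linear
system. See also Jin and Sahlsten \cite{JS1,JS2} for projections of self-similar
measures. The theorem in \cite{ARW} holds for all $r\neq0$, and by the example
above it has no analogue for two linear systems. Here one has to use the
arithmetic of $r$, and we do so through the following condition.

\begin{defn}\label{def:dioph}
A real number $r\neq0$ is \emph{Diophantine} (for $p,q$) if there is a $C$ with
the following property. If $N,H\geq3$, if $a,b$ are integers with
$|a|,|b|\leq N$, and if $x$ is a positive rational with $\hgt(x)\leq H$, then
$|r|xp^aq^b$ either equals $1$ or differs from $1$ by at least
$\exp(-C(\log N)^C\log H)$.
\end{defn}

Every non-zero real algebraic number is Diophantine, and the numbers that are
not form a set of Hausdorff dimension zero (Section \ref{sub:dioph}). Our main
result is the following.

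\begin{thm}\label{thm:main}
Let $\mu,\nu$ be Bernoulli measures in bases $p,q$ with $\dim\mu+\dim\nu>1$. If
$r$ is Diophantine, and in particular if $r\neq0$ is algebraic, then
$\mu*S_r\nu$ is absolutely continuous, with density in $L\log L$.
\end{thm}

The proof is completed in Section \ref{sub:main-proof}. The threshold cannot be
lowered, since the convolution is singular when $\dim\mu+\dim\nu<1$.

\subsection{Slices and sumsets}

A projection of full dimension need not conserve dimension in the sense of
Furstenberg \cite{Fu}. Rapaport \cite{Ra} constructed a self-similar measure of
dimension greater than one that has discrete conditional measures in some
directions. In our setting this does not happen in Diophantine directions.

\begin{thm}\label{thm:slices}
Under the hypotheses of Theorem \ref{thm:main}, almost every conditional measure
of $\mu\times\nu$ on the fibers of $\pi_r$ is exact dimensional, with dimension
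$\dim\mu+\dim\nu-1$.
\end{thm}

\begin{cor}\label{cor:sets}
Let $X,Y\subseteq[0,1]$ be the sets whose expansions in bases $p,q$ are given by
two sofic shifts, for example shifts of finite type. Suppose that
$\dim X+\dim Y>1$ and that $r$ is Diophantine. Then $X+rY$ has positive Lebesgue
measure. If $X,Y$ are missing-digit sets, then moreover
\[
\dim\bigl(X\cap(z-rY)\bigr)=\dim X+\dim Y-1
\]
for a set of $z$ of positive Lebesgue measure.
\end{cor}

See Section \ref{sub:slices}. In particular $C_{1/3}+C_{1/4}$ has positive
measure, which as far as we know was open; these sets are too thin for
Newhouse's gap lemma. The second assertion says that the upper bound in
Furstenberg's intersection conjecture, proved by Shmerkin \cite{Sh} and Wu
\cite{Wu1}, is attained at every non-zero algebraic slope.

Some hypothesis on $r$ is needed even for sets, for the reason found in
\cite{NPS}. Take $p,q$ large, and let $X,Y$ consist of the numbers with digits
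at most $p/10$ and $q/10$. Their dimensions are close to $1$. If $a,b\geq0$ and
$|rp^a-q^b|<1$, then $\|p^az\|\leq1/3$ for all $z\in X+rY$. For a dense
$G_\delta$ set of $r>0$ this happens for infinitely many $a$, and then $X+rY$ is
a null set.

\subsection{Numbers with few digits in two bases}\label{sub:energy}

The Fourier transform of $\mu*\nu$ is large at numbers that have few non-zero
digits in both bases. Senge and Straus \cite{SeSt} proved that only finitely
many integers have at most $K$ such digits, and Schlickewei \cite{Sc} bounded
their number. Stewart \cite{St} showed that an integer of length $n$ has at
least $c\log n/\log\log n$ non-zero digits in the two bases together. This is
far too little to give Fourier decay that is summable over $n$. Instead of
improving it, we count the lengths at which few digits can occur.

Fix $r>0$. A \emph{site} is a pair $v=(p,i)$ or $v=(q,j)$, with $i,j\in\Z$, such
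that the number $\lambda_v=p^{-i}$, respectively $\lambda_v=rq^{-j}$, is less
than $1$. Its \emph{time} is $\tau_v=\log_p(1/\lambda_v)$. We write $v\in I$ when
$\tau_v\in I$. The \emph{energy} of $\xi\in\R$ on an interval $I$ is
\[
E_I(\xi)=\sum_{v\in I}\|\lambda_v\xi\|^2,
\]
and for integers $0\leq s\leq t$ we set
\[
\kappa(s,t)=\min\{E_{(s,t]}(\xi)\,:\,p^t\leq\xi\leq p^{t+1}\}.
\]
When $r=1$, an integer with $K$ non-zero digits in the two bases has energy
$O(K)$. The next theorem requires no assumption on $r$.

\begin{thm}\label{thm:count}
For every $\varepsilon>0$ there is a $C_\varepsilon$ such that, for all integers
$s\geq0$, $n\geq1$ and all $K\geq0$,
\[
\#\{t\in\Z\,:\,s+n\leq t<s+2n,\ \kappa(s,t)\leq K\}\leq C_\varepsilon e^{\varepsilon K}.
\]
\end{thm}

See Section \ref{sub:count-proof}. Summing over $K$ and over dyadic ranges
gives, for every $\varepsilon>0$ and $n\geq2$,
\begin{equation}\label{eq:sum}
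\sum_{t=s}^{s+n}e^{-\varepsilon\kappa(s,t)}\lesssim_\varepsilon\log n.
\end{equation}

\subsection{The method}

We show that the entropy that $\mu*S_r\nu$ lacks at scale $p^{-t}$, its
\emph{deficit}, is summable in $t$. This route to absolute continuity goes back
to Garsia \cite{Ga} and was developed by Varj\'u \cite{Va} and Kittle \cite{Ki}.
Since the dimension inequality is strict, we can afford to erase a small random
proportion of the digits and restore them in stages.

In Section \ref{sec:L2} we start from the subexponential $L^2$ bound of
\cite{NPS} and improve it using Theorem \ref{thm:count} and a renewal
inequality. The outcome is that, among the first $n$ scales, all but a negligible
part of the deficit lies on $\exp(O((\log n)^{1/3}))$ scales. These may form
clusters, on which our Fourier estimates give nothing useful.

Section \ref{sec:entropy} deals with the clusters. The Diophantine condition
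implies that the deficit of a cluster would disappear if the digits in any one
of $c\log n/\log\log n$ disjoint windows of earlier times were made fully random.
Hence the total influence of the digits on the entropy is much larger than the
deficit. This gives a differential inequality, which forces the deficit to
collapse as the last erased digits are restored.

\subsection{Open problems}

Our results leave the following questions unanswered.
\begin{enumerate}
\item Does Theorem \ref{thm:main} hold for all ergodic invariant measures, or
Corollary \ref{cor:sets} for all closed invariant sets? Independence of the
digits is essential to our proof.
\item Does $C_{1/3}+C_{1/4}$ contain an interval? Is the density of the
convolution of the natural measures square integrable?
\item Is there an effective lower bound for the measure of $X+Y$? The constant
in Theorem \ref{thm:count} comes from the subspace theorem, and our proof does
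not make it effective.
\end{enumerate}

\subsection{Summary of notation}

The symbols below are used in more than one section.

\medskip
\begin{tabular}{ll}
\hline
$v,\lambda_v,\tau_v$ & A site, its scale and its time.\\
$E_I(\xi)$, $\kappa(s,t)$ & Energy, and least energy of a frequency of size $p^t$.\\
$h_t(Y)$, $d_Y(t)$ & Entropy and deficit of $Y$ at scale $p^{-t}$.\\
$D_v$, $\omega_v$ & The digit and the type at $v$.\\
$U$, $\eta_0$ & The test digit, and the width of its spectrum.\\
$X_s$, $X_s^\vartheta$ & Sum over the sites after time $s$, without and with erasures.\\
$W_I^{(i)}$, $Z^{(i)}(s,t)$ & Fourier weight and partition function at erasure rate $i\theta$.\\
$M(n)$ & $\exp((\log n)^{1/3})$.\\
\hline
\end{tabular}

\section{Preliminaries}

\subsection{Diophantine approximation}\label{sub:dioph}

The vectors of prime exponents of $p$ and $q$ are linearly independent, so
\begin{equation}\label{eq:height}
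\log\hgt(p^aq^b)\gtrsim\max\{|a|,|b|\}\qquad(a,b\in\Z).
\end{equation}
We use two deep results. The first is Baker's bound for linear forms in
logarithms, in the refined form that holds when the number of large height has
exponent one.

\begin{thm}[Baker \cite{Ba}]\label{thm:baker}
Let $\alpha_1,\ldots,\alpha_m$ be positive real algebraic numbers. There is a $C$
such that, for all integers $b_i$ with $|b_i|\leq N$, all $H\geq3$ and all
positive rationals $x$ with $\hgt(x)\leq H$, the number
$x\alpha_1^{b_1}\cdots\alpha_m^{b_m}$ either equals $1$ or differs from $1$ by at
least
\[
\exp\Bigl(-C\log H\cdot\log\bigl(2+\tfrac{N}{\log H}\bigr)\Bigr).
\]
\end{thm}

In \cite{Ba} the lower bound for the linear form is
$\delta^{C\log H}e^{-\delta N}$, for any $0<\delta<1/2$. The statement above
follows by taking $\delta=\min\{1/4,(\log H)/N\}$.

The second result is a consequence of the $p$-adic subspace theorem. For a
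non-zero integer $x$, let $x^*$ be the largest divisor of $|x|$ that is coprime
to $pq$.

\begin{thm}[Evertse {\cite[Corollary 1]{Ev}}]\label{thm:evertse}
For all $m$ and $\delta>0$ there is a $c>0$ with the following property. If
$x_1,\ldots,x_m$ are non-zero integers with greatest common divisor $1$ and sum
$0$, and no proper non-empty subsum vanishes, then
\[
x_1^*\cdots x_m^*\geq c\max_i|x_i|^{1-\delta}.
\]
\end{thm}

Theorem \ref{thm:baker}, applied to $p,q,|r|$, shows that non-zero algebraic
numbers are Diophantine. If $r$ is not Diophantine, then for every $C$ there are
infinitely many $(a,b,x)$ with $\bigl||r|xp^aq^b-1\bigr|<(NH)^{-C}$, where
$N=\max\{|a|,|b|,3\}$ and $H=\max\{\hgt(x),3\}$. The number of triples with given
$N,H$ is polynomial in $NH$, so these $r$ form a set of dimension zero. The
Diophantine property persists if $r$ is multiplied by a non-zero rational, or if
$p,q$ are replaced by powers.

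\subsection{Entropy}

All random variables have finite variance, and summands are independent. Let $h$
be differential entropy (see \cite{CT}) and let $\mathcal N$ be a standard
Gaussian. For an integer $t$ define
\[
h_t(Y)=h(Y+p^{-t}\mathcal N),\qquad d_Y(t)=h_t(Y)-h_{t+1}(Y)\geq0.
\]
We call $d_Y(t)$ the \emph{deficit} of $Y$ at time $t$. If $Y$ is bounded and
$h_t(Y)\geq-A$ for all $t$, then $Y$ has a density and $h(Y)\geq-A$. This follows
from lower semi-continuity of entropy relative to a Gaussian.

We use the submodularity inequality of \cite{KV,Ma}:
\begin{equation}\label{eq:submod}
0\leq h_t(Y+Y'+Y'')-h_t(Y+Y')\leq h_t(Y+Y'')-h_t(Y).
\end{equation}
Both differences are mutual informations with $Y''$, so this is the data
processing inequality. Taking $Y''$ Gaussian gives
\begin{equation}\label{eq:mono}
d_{Y+Y'}(t)\leq d_Y(t).
\end{equation}
Equivalently, $h_t(Y+Y')-h_t(Y)$ is non-decreasing in $t$.

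\begin{lem}\label{lem:deficit}
Let $u_\sigma$ be the density of $Y+\sigma\mathcal N$, and put
\[
\Psi_Y(t)=\int_{p^{-t-1}}^{p^{-t}}\|\sigma u_\sigma'\|_1^2\,\frac{d\sigma}{\sigma}.
\]
Then $d_Y(t)\lesssim\Psi_Y(t)^{1/3}\lesssim1$.
\end{lem}

\begin{proof}
Let $V=\E(\mathcal N\,|\,Y+\sigma\mathcal N)$. This is the value of
$-\sigma u_\sigma'/u_\sigma$ at $Y+\sigma\mathcal N$. De Bruijn's identity states
that $\sigma\frac{d}{d\sigma}h(Y+\sigma\mathcal N)=\E V^2$. Now
$\E|V|=\|\sigma u_\sigma'\|_1\leq1$, $\E V^4\leq3$, and
$\E V^2\leq(\E|V|)^{2/3}(\E V^4)^{1/3}$. Integrate and apply H\"older's
inequality.
\end{proof}

Put $\eta_0=1/(2pq)$. Fix an integer-valued random variable $U$, the \emph{test
digit}, such that $x\mapsto\E e^{2\pi ixU}$ is smooth and vanishes for
$\|x\|\geq\eta_0$. The normalized autocorrelation of a narrow bump function on
$\R/\Z$ is such a characteristic function. The next lemma compares $U$ with a
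real digit. It is in the spirit of the comparisons between noise and erasures in
information theory, such as \cite{Sa}.

\begin{lem}\label{lem:compare}
Let $D$ take finitely many integer values, whose differences generate $\Z$. There
is a $C$, depending only on the laws of $D$ and $U$, such that for all
$Y,\lambda,t$,
\[
h_t(Y+\lambda U)-h_t(Y)\leq C\bigl(h_t(Y+\lambda D)-h_t(Y)\bigr).
\]
\end{lem}

\begin{proof}
Let $f_k$ be the density of $Y+p^{-t}\mathcal N+\lambda k$, and let
$\rho(k)=\|\sqrt{f_k}-\sqrt{f_0}\|_2$. The function $\rho$ is even and
subadditive. With $\bar f=\E f_D$,
\[
h_t(Y+\lambda D)-h_t(Y)=\sum_a\PP(D=a)\int f_a\log\frac{f_a}{\bar f}
\geq\sum_a\PP(D=a)\bigl\|\sqrt{f_a}-\textstyle\sqrt{\bar f}\bigr\|_2^2.
\]
So the left hand side is at least $c\rho(a-a')^2$ for any two values $a,a'$ of
$D$, and hence at least $c\rho(1)^2$.

Now let $w_k=\PP(U=k)$ and $g=\E f_U$, so that $f_k\leq g/w_k$. For $A\geq1$ we
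have $x\log x-x+1\lesssim(1+\log A)(\sqrt x-1)^2$ on $[0,A]$. Convexity of the
squared Hellinger distance gives
\[
\|\sqrt{f_k}-\sqrt g\|_2^2\leq\E\rho(k-U)^2\lesssim(1+k^2)\rho(1)^2.
\]
Therefore
\[
h_t(Y+\lambda U)-h_t(Y)=\sum_kw_k\int f_k\log\frac{f_k}{g}
\lesssim\rho(1)^2\sum_kw_k\Bigl(1+\log\frac1{w_k}\Bigr)(1+k^2).
\]
The series converges because $w_k$ decays faster than any power of $|k|$.
\end{proof}

\subsection{Types and erasures}\label{sub:model}

We now put the measures of Theorem \ref{thm:main} in a convenient form. The
changes below affect neither the hypotheses nor the conclusions of Theorems
\ref{thm:main} and \ref{thm:slices}. Reflecting $\nu$ if necessary, we assume
$r>0$. Each measure has positive dimension, so it uses at least two digits.
Subtract the least digit in use and divide by the greatest common divisor of the
results. This multiplies $r$ by a rational, and afterwards the differences of
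the digits generate $\Z$ in each base.

Next we condition on types, as in \cite{GSSY}, in order to turn entropy into an
$L^2$ quantity. Group the digits into blocks of length $m$. The \emph{type} of a
block is the empirical distribution of its first $m-1$ digits. Given the type,
these digits are uniformly distributed on a set $T$, and the last digit is
independent of them. Since there are only polynomially many types,
$\E\log|T|=mH(\alpha)-O(\log m)$. We take $m$ large and rename $p^m,q^m$ as
$p,q$.

We arrive at the following situation. Each site $v$ carries a type $\omega_v$
and a digit $D_v$ of the corresponding base. The pairs $(\omega_v,D_v)$ take
finitely many values, are independent, and are identically distributed within
each base. Given $\omega_v$, the differences of the possible values of $D_v$
generate $\Z$. Finally, there is a $\theta\in(0,1/4)$, which we fix, such that the
numbers
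\[
\chi_v=4\theta+(1-4\theta)\sum_a\PP(D_v=a\,|\,\omega_v)^2
\]
satisfy
\begin{equation}\label{eq:super}
-\frac{\E\log\chi_{(p,i)}}{\log p}-\frac{\E\log\chi_{(q,j)}}{\log q}>1.
\end{equation}
For an integer $s\geq0$ let
\[
X_s=\sum_{\tau_v>s}\lambda_vD_v.
\]
Then $|X_s|\lesssim p^{-s}$. For large $s$, the measure $\mu*S_r\nu$ is a finite
convex combination of translates of the law of $X_s$.

An \emph{erasure profile} is a family $\vartheta=(\vartheta_v)$ of numbers in
$[0,1]$. Erase each site $v$ independently with probability $\vartheta_v$, and let
$X_s^\vartheta$ be the part of $X_s$ coming from the remaining sites. For the
constant profile $\theta$ we write $X_s^\theta$. The types and erasures form the
\emph{environment}. Entropies and deficits of $X_s^\vartheta$ are always computed
given the environment, and from now on $\E$ denotes the average over it. By
\eqref{eq:submod} and \eqref{eq:mono}, lowering $\vartheta$ or $s$ can only
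increase $\E h_t(X_s^\vartheta)$ and decrease $\E d_{X_s^\vartheta}(t)$.

Let $\varphi_v(x)=\sum_a\PP(D_v=a\,|\,\omega_v)e^{2\pi iax}$. For $i=1,2,3,4$
define
\[
W_I^{(i)}(\xi)=\prod_{v\in I}\bigl(i\theta+(1-i\theta)|\varphi_v(\lambda_v\xi)|^2\bigr).
\]
This is the squared modulus of the characteristic function of the sum over $I$,
averaged over erasures at rate $i\theta$. The ratio of corresponding factors of
$W^{(i)}$ and $W^{(i+1)}$ is at most $1-\theta(1-|\varphi_v|^2)$, and
$1-|\varphi_v(x)|^2\gtrsim\|x\|^2$. So there is a $c_0>0$ with
\begin{equation}\label{eq:cool}
W_I^{(i)}\leq e^{-c_0E_I}\,W_I^{(i+1)}\qquad(i=1,2,3).
\end{equation}

\section{Frequencies of small energy}

In this section $r>0$ is arbitrary.

\subsection{Sparse expansions}

The following observation is the starting point of the Erd\H{o}s--Kahane
argument. Recall that $1/\lambda_v$ equals $p^i$ or $q^j/r$.

\begin{lem}\label{lem:expand}
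Fix one of the two bases. Let $I=(a,b]$, with $a\geq0$, contain a site of that
base, and let $v_0$ be the latest such site. For $\xi\in\R$, let $A$ be an
integer nearest to $\lambda_{v_0}\xi$. Then
\[
\xi=\frac{A}{\lambda_{v_0}}+\sum_v\frac{c_v}{\lambda_v}+O(p^a),
\]
where $v$ runs over the other sites of that base in $I$, and the $c_v$ are
bounded integers. At most $CE_I(\xi)$ of them are non-zero. All of them vanish if
$\|\lambda_v\xi\|\leq\eta_0$ for every $v\in I$.
\end{lem}

\begin{proof}
We treat the base $p$; for $q$, argue in the same way with $r\xi$. Write
$\xi p^{-i}=A_i+\varepsilon_i$ with $A_i\in\Z$ and $|\varepsilon_i|\leq1/2$. The
integer $c_i=A_i-pA_{i+1}=p\varepsilon_{i+1}-\varepsilon_i$ is bounded, and it
vanishes when $|\varepsilon_i|,|\varepsilon_{i+1}|\leq\eta_0$. If $i_0$ and $i_1$
are the least and greatest integers in $I$, then
$A_{i_0}p^{i_0}=A_{i_1}p^{i_1}+\sum_{i_0\leq i<i_1}c_ip^i$, and this differs from
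$\xi$ by at most $p^{i_0}$.
\end{proof}

\subsection{Pairs of frequencies}

By choosing $r$ suitably, a single frequency can be given very small energy. When
two frequencies are compared, $r$ cancels. If $p^t\leq\xi\leq p^{t+1}$ and
$2\leq2^j\leq t$, we call
\[
e(j)=E_{(t-2^j,\,t-2^{j-1}]}(\xi)
\]
the energy of $(t,\xi)$ at \emph{level} $j$. The level of a pair of distinct
integers $t,t'$ is $\lfloor\log_2|t-t'|\rfloor$.

In the next two lemmas $t>t'$ is a pair of level $k$, with $t'\geq2^k$. We take
$\xi\in[p^t,p^{t+1}]$ and $\xi'\in[p^{t'},p^{t'+1}]$, and write $e(j),e'(j)$ for
the energies.

\begin{lem}\label{lem:pair-baker}
There are $c_1,g_0>0$ such that, for all integers $g$ with $g_0\leq g\leq k$,
\[
\sum_{k-g<j\leq k}\bigl(e(j)+e'(j)\bigr)\geq\frac{2c_1g}{\log g}.
\]
\end{lem}

\begin{proof}
Let $w=\lceil\log_2(C'g)\rceil$, where $C'$ is a large constant. It suffices to
show that, for $k-g\leq j\leq k-w$, the total energy at the levels in $(j,j+w]$
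is at least $\eta_0^2$. Suppose it is smaller. Apply Lemma \ref{lem:expand} to
$\xi$ on $(t-2^{j+w},t-2^j]$, in both bases. All the $c_v$ vanish, so
\[
\frac{rAp^{t-2^j}}{Bq^b}=1+O\bigl(p^{-2^{j+w}}\bigr)
\]
with positive integers $A,B\asymp p^{2^j}$. Dividing by the same relation for
$\xi'$ gives
\[
\frac{AB'}{A'B}\,p^{t-t'}q^{b'-b}=1+O\bigl(p^{-2^{j+w}}\bigr).
\]
The exponents on the left are $O(2^k)$, and the fraction has height at most
$\exp(C2^j)$. Since $2^{k-j}\geq2^w$ is large, \eqref{eq:height} shows that the
left hand side is not $1$. By Theorem \ref{thm:baker} it differs from $1$ by at
least
\[
\exp\bigl(-C2^j\log(2+2^{k-j})\bigr)\geq\exp(-Cg2^j).
\]
For large $C'$ this is a contradiction.
\end{proof}

Lemma \ref{lem:pair-baker} applies to any number of levels, but gives little
energy per level. The next lemma applies to a bounded number of levels and gives
as much energy per level as we like.

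\begin{lem}\label{lem:pair-subspace}
For every $Q\geq2$ there are integers $w\lesssim\log Q$ and $k_0$ such that, if
$k\geq k_0$,
\[
\sum_{k-w<j\leq k}\bigl(e(j)+e'(j)\bigr)\geq2Q.
\]
\end{lem}

\begin{proof}
Choose the least $w$ with $2^w\geq C'Q^2$, where $C'$ is a large constant
independent of $Q$. Put $\ell_1=2^{k-w}$ and $\ell_2=2^{k-1}$, and suppose that
the inequality fails. Lemma \ref{lem:expand} on $(t-\ell_2,t-\ell_1]$ gives
\[
P=\xi\bigl(1+O(p^{-\ell_2})\bigr),\qquad T=r\xi\bigl(1+O(p^{-\ell_2})\bigr).
\]
Here $P$ is a sum of $O(Q)$ terms $up^i$ with $t-\ell_2<i\leq t$, $T$ is a sum of
$O(Q)$ terms $uq^j$ with the site $(q,j)$ in $(t-\ell_2,t]$, and the $u$ are
non-zero integers of size $O(p^{\ell_1})$. Define $P',T'$ from $\xi'$ in the same
way. Then
\begin{equation}\label{eq:cross}
PT'-P'T-\rho=0,\qquad\text{where }|\rho|\lesssim p^{-\ell_2}PT'.
\end{equation}
Expand the two products, and call the resulting terms those of the first and the
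second kind. There are $m\lesssim Q^2$ terms, each of the form $up^iq^j$ with
$0<|u|\lesssim p^{2\ell_1}$. The exponents $i$, and also the exponents $j$, lie in
an interval of length $O(2^k)$. Multiplying \eqref{eq:cross} by a suitable
$p^aq^b$, we may assume that all exponents are non-negative and that all terms
have size at most $\exp(C2^k)$. Then $\rho$ is an integer.

Partition the terms, together with $-\rho$ if it is non-zero, into minimal
vanishing subsums. For such a subsum let $\Delta$ be the greatest common divisor
of its members, and let $\Delta H$ be the largest of their absolute values.

Suppose that a subsum does not contain $-\rho$. Theorem \ref{thm:evertse} with
$\delta=1/2$ gives $H\lesssim_Qp^{4m\ell_1}$. The exponents of $p$ in two terms of
different kinds differ by at least $2^{k-1}$. If the subsum contained both kinds,
\eqref{eq:height} would therefore give $Hp^{2\ell_1}\gtrsim\exp(c2^k)$. As
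$m\ell_1\lesssim2^k/C'$, this is impossible when $C'$ and then $k$ are large. So
the subsum consists of terms of one kind.

The terms of the first kind have non-zero total. Hence $\rho\neq0$, and this
total is also the sum of the terms of the first kind in the subsum containing
$-\rho$. For that subsum, \eqref{eq:cross} gives
$|\rho|\lesssim mp^{-\ell_2}\Delta H$. By Theorem \ref{thm:evertse}, for any fixed
$\delta>0$,
\[
H^{1-\delta}\lesssim_{Q,\delta}p^{2m\ell_1}\,\frac{|\rho|}{\Delta}
\lesssim_Qp^{2m\ell_1-\ell_2}H\leq p^{-\ell_2/2}H.
\]
Thus $p^{\ell_2/2}\lesssim_{Q,\delta}H^\delta\leq\exp(C\delta2^k)$. For small
$\delta$ and large $k$ this is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}\label{sub:count-proof}

Let $\mathcal T$ be the set to be counted. For each $t\in\mathcal T$ choose a
frequency attaining $\kappa(s,t)$. Let $e_t(j)$ be its energy at level $j$ when
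$2\leq2^j\leq n$, and let $e_t(j)=0$ otherwise. Then $\sum_je_t(j)\leq K$, and the
two preceding lemmas apply to every pair in $\mathcal T$.

A finite set of integers whose pairs have only $m$ different levels has at most
$2^m$ elements. Indeed, if $k$ is the highest level, the set splits into two
parts of diameter less than $2^k$, and we can use induction. So we look for a
large subset of $\mathcal T$ with few levels.

\emph{Step 1: reduction to $O(K+1)$ levels.} Let $g\geq g_0$ be a power of two.
The \emph{$g$-intervals} are $I_i=[ig,(i+1)g)$, $i\geq0$. Call $I_i$ \emph{heavy}
for $t$ if $i=0$ or if $\sum_{j\in I_{i-1}\cup I_i}e_t(j)\geq c_1g/\log g$. The
number of heavy intervals for a given $t$ is at most
\[
N_g=1+\frac{2K\log g}{c_1g}.
\]
By Lemma \ref{lem:pair-baker}, the $g$-interval containing the level of a pair is
heavy for at least one member of the pair.

Fix a large power of two $g_1$, depending only on $\varepsilon$. Let $g_2$ be the
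least power of two with $g_2\geq g_1$ and $N_{g_2}<2$. For
$g=g_2,g_2/2,\ldots,g_1$ we construct $\mathcal T_g\subseteq\mathcal T$ whose
levels lie in at most $N_g$ of the $g$-intervals. We can take
$\mathcal T_{g_2}=\mathcal T$, since all its levels lie in $[0,g_2)$. Given
$\mathcal T_{2g}$, split each of its intervals in half, and classify its members
according to which halves are heavy for them. Let $\mathcal T_g$ be a largest
class. Its levels lie in the halves that are heavy for all its members, and
$|\mathcal T_g|\geq4^{-N_{2g}}|\mathcal T_{2g}|$.

There are $O(\log(K+2))$ steps, and $\sum(\log g)/g$ converges over the powers of
two. So if $g_1$ is large enough, $\mathcal T'=\mathcal T_{g_1}$ satisfies
\[
|\mathcal T|\leq(K+2)^Ce^{\varepsilon K}|\mathcal T'|.
\]
The levels of $\mathcal T'$ lie in a set $\mathcal L$ with
$|\mathcal L|\leq g_1N_{g_1}\lesssim_\varepsilon K+1$.

\emph{Step 2: reduction to $\varepsilon K+O(1)$ levels.} Let $Q,w,k_0$ be as in
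Lemma \ref{lem:pair-subspace}. For $t\in\mathcal T'$ put
\[
\mathcal B_t=\Bigl\{k\in\mathcal L\,:\,\sum_{k-w<j\leq k}e_t(j)\geq Q\Bigr\}.
\]
Then $|\mathcal B_t|\leq wK/Q$, and $w/Q\to0$ as $Q\to\infty$. So we can choose
$Q$, depending only on $\varepsilon$, such that $w/Q\leq\varepsilon$ and
$\mathcal L$ has at most $e^{\varepsilon(K+1)}$ subsets of size at most $wK/Q$.
Classify the members of $\mathcal T'$ by $\mathcal B_t$. By Lemma
\ref{lem:pair-subspace}, the levels of each class lie in
$\mathcal B_t\cup[0,k_0)$. Hence
$|\mathcal T'|\leq e^{\varepsilon(K+1)}2^{\varepsilon K+k_0}$. Altogether
$|\mathcal T|\lesssim_\varepsilon e^{4\varepsilon K}$, and $\varepsilon$ was
arbitrary.\qed

\subsection{Resonant times}

We also need to count times using only the energy in a short window.

\begin{lem}\label{lem:resonant}
There is a constant $C_1$ with the following property. Let $n$ be large,
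$L=\lceil C_1\log n\rceil$ and $K\geq1$. Call an integer $t$ \emph{$(K,L)$-resonant}
if $t\geq L$ and $\kappa(t-L,t)\leq K$. Then an interval of length $n$ contains at
most $\exp(CK\log(2+L/K))$ resonant times.
\end{lem}

\begin{proof}
Let $t$ be resonant, let $\xi$ attain $\kappa(t-L,t)$, and let $(q,j)$ be the
latest site of base $q$ with time at most $t$. Lemma \ref{lem:expand} gives
\[
\xi p^{-t}=x+O(p^{-L}),\qquad r\xi q^{-j}=y+O(p^{-L}).
\]
Here $x,y\asymp1$ are polynomials in $1/p$ and $1/q$ respectively, of degree
$O(L)$, with bounded integer coefficients of which $O(K)$ are non-zero. There are
at most $\exp(CK\log(2+L/K))$ possible pairs $(x,y)$. If two times $t\neq t'$ in
the interval gave the same pair, we would have $p^{t-t'}q^{j'-j}=1+O(p^{-L})$. By
Theorem \ref{thm:baker} the left hand side differs from $1$ by at least $n^{-C}$,
so this is impossible for large $C_1$.
\end{proof}

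\section{Concentration of the deficit on few scales}\label{sec:L2}

We work in the setting of Section \ref{sub:model}. The Diophantine condition on
$r$ is not used until Section \ref{sec:entropy}.

\subsection{Partition functions}

An \emph{$s$-cell} is an interval $[kp^s,(k+1)p^s]$ with $k\in\Z$. For integers
$0\leq s\leq t$ define
\[
Z^{(i)}(s,t)=\sup_J\sum_{J'\subseteq J}\max_{J'}W^{(i)}_{(s,t]},
\]
where $J$ runs over $t$-cells and $J'$ over $s$-cells. This quantity depends only
on the types in $(s,t]$, so disjoint windows give independent random variables.
Clearly
\begin{equation}\label{eq:submult}
1\leq Z^{(i)}(s,t)\leq p^{t-s},\qquad
Z^{(i)}(s,u)\leq Z^{(i)}(s,t)Z^{(i)}(t,u)\quad(s\leq t\leq u).
\end{equation}

The next lemma is a version, with random types, of the correlation dimension
theorem of \cite{NPS}. The proof follows the same plan: average over the slope,
then use submultiplicativity along an irrational rotation.

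\begin{lem}\label{lem:subexp}
For every $\eta>0$ there is a $\gamma\in(0,1/3]$ such that
$\E Z^{(4)}(s,t)^\gamma\lesssim_\eta e^{\gamma\eta(t-s)}$ for all $0\leq s\leq t$.
\end{lem}

\begin{proof}
Let $\ell$ be large and $\ell'=\lfloor\ell\log_qp\rfloor$. Define $u_s\in[1,q)$ by
letting $\log_qu_s$ be the fractional part of $\log_q(rp^s)$. The window
$(s,s+\ell]$ contains sites with scales $p^{-s}p^{-i}$ for $1\leq i\leq\ell$, and
$p^{-s}u_sq^{-j}$ for $1\leq j\leq\ell'$. Let $W$ be the product of the
corresponding factors of $W^{(4)}$, so that $W^{(4)}_{(s,s+\ell]}\leq W$. Given the
types, $W$ is the characteristic function of $p^{-s}(A+u_sB)$, where
\[
A=\sum_{i\leq\ell}a_ip^{-i},\qquad B=\sum_{j\leq\ell'}b_jq^{-j}.
\]
The $a_i,b_j$ are independent. Each is set to zero with probability $4\theta$, and
is otherwise the difference of two independent copies of the digit. So it
vanishes with probability $\chi_v$, and we denote these probabilities by
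$\chi_i,\chi_j'$. With the types still fixed, put
\[
\Phi(u)=p^\ell\,\PP(|A+uB|\leq p^{-\ell}).
\]

We claim that $Z^{(4)}(s,s+\ell)\lesssim\Phi(u_s)$. Since $A+u_sB$ is bounded,
there is a fixed Schwartz function $\phi$ such that $W$ equals its convolution
with $p^{-s}\phi(p^{-s}\cdot)$. As $W\geq0$, every $s$-cell $J'$ satisfies
\[
\max_{J'}W\lesssim p^{-s}\int W(\xi)\bigl(1+p^{-s}\operatorname{dist}(\xi,J')\bigr)^{-3}d\xi.
\]
Summing over $J'$ gives $Z^{(4)}(s,s+\ell)\lesssim p^{-s}\sup_J\int_JW$, where $J$
runs over $(s+\ell)$-cells. Now majorize $1_J$ by a non-negative function with
integral $O(p^{s+\ell})$ whose Fourier transform is supported in
$[-p^{-s-\ell},p^{-s-\ell}]$. Parseval's formula gives the claim.

Next we average over $u$. Splitting according to the size of $B$ gives
\[
\int_1^q\Phi(u)\,du\lesssim\sum_{k=0}^{\ell}p^k\,\PP(|A|\leq Cp^{-k})\,\PP(|B|\leq Cp^{-k}).
\]
If $|A|\leq Cp^{-k}$, then $\sum_{i\leq k}a_ip^{-i}$ takes one of $O(1)$ values in
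$p^{-k}\Z$. This sum has a non-negative characteristic function, so its largest
atom is at $0$. Since $|a_i|<p$, it vanishes only when $a_1=\cdots=a_k=0$. The
same reasoning applies to $B$. Hence
\[
\int_1^q\Phi(u)\,du\lesssim\sum_{k=0}^{\ell}p^k\prod_{i\leq k}\chi_i\prod_{j\leq k\log_qp}\chi_j'.
\]
By \eqref{eq:super} and the law of large numbers, the right hand side almost
surely remains bounded as $\ell\to\infty$. It is always $O(p^\ell)$. Jensen's
inequality and dominated convergence now show that the function
$F(u)=\E\log(1+\Phi(u))$ satisfies $\int_1^qF=o(\ell)$.

The function $F$ is a step function that does not depend on $s$. The sequence
$(\log_qu_{s+j\ell})_{j\geq0}$ is an orbit of an irrational rotation, so it
equidistributes uniformly in $s$. We can therefore fix $\ell$ such that, for all
$s$ and $m$,
\[
\sum_{j<m}\E\log Z^{(4)}\bigl(s+j\ell,s+(j+1)\ell\bigr)\leq\tfrac12\eta\ell m+O_\eta(1).
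\]
These logarithms are independent and lie in $[0,\ell\log p]$. For a random
variable $V$ with values in this interval, Hoeffding's lemma gives
$\E e^{\gamma V}\leq\exp(\gamma\E V+\gamma^2(\ell\log p)^2)$. Choose $\gamma$ with
$\gamma\ell(\log p)^2\leq\eta/2$ and apply \eqref{eq:submult}.
\end{proof}

\subsection{A renewal inequality}

Given $\gamma\in(0,1/3]$, put
\[
\Lambda^{(i)}(n)=\sup\{\E Z^{(i)}(s,t)^\gamma\,:\,0\leq s\leq t\leq s+n\}.
\]
The next proposition says that a window of length $n$ without resonant times is
hardly worse than a window of length $\log n$. Let $L=\lceil C_1\log n\rceil$, as
in Lemma \ref{lem:resonant}.

\begin{prop}\label{prop:renewal}
Let $i\in\{2,3\}$, let $n$ be large in terms of $\gamma$, and put
$\Lambda=\Lambda^{(i+1)}(L)$. Suppose that
\begin{equation}\label{eq:K}
\tfrac18c_0\gamma K\geq\log\Lambda+2\log\log n.
\end{equation}
If $0\leq s\leq b\leq s+n$ and $[s,b)$ contains no $(K,L)$-resonant time, then
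$\E Z^{(i)}(s,b)^\gamma\leq4\Lambda$.
\end{prop}

\begin{proof}
If $b\leq s+L$ there is nothing to prove. For $b>s+L$ we first show that
\begin{equation}\label{eq:renewal}
Z^{(i)}(s,b)\leq2Z^{(i+1)}(s,s+L)\Bigl(1+\sum_{t=s+L}^{b-1}e^{-c_0\kappa(s,t)/4}Z^{(i)}(t,b)\Bigr).
\end{equation}
Fix a $b$-cell. In each of its $s$-cells choose a point $\xi$ at which
$W^{(i)}_{(s,b]}$ is largest. Let $t(\xi)$ be the least integer $t\in[s+L,b)$ with
\[
E_{(s,t]}(\xi)\geq\kappa(s,t)/4,
\]
and let $t(\xi)=b$ if there is no such integer.

Suppose that $\xi,\xi'$ lie in the same $t$-cell and that $t(\xi)=t(\xi')=t$. Then
$|\xi-\xi'|<p^{s+L}$. Otherwise $p^u\leq|\xi-\xi'|\leq p^{u+1}$ for some integer
$u\in[s+L,t)$, and
\[
\kappa(s,u)\leq E_{(s,u]}(\xi-\xi')\leq2E_{(s,u]}(\xi)+2E_{(s,u]}(\xi')<\kappa(s,u).
\]
So, inside a given $t$-cell, the $s$-cells with $t(\xi)=t$ are contained in two
$(s+L)$-cells. By \eqref{eq:cool} their chosen points satisfy
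\[
W^{(i)}_{(s,b]}(\xi)\leq W^{(i+1)}_{(s,s+L]}(\xi)\,e^{-c_0E_{(s,t]}(\xi)}\,W^{(i)}_{(t,b]}(\xi).
\]
Summing over these $s$-cells, then over the $t$-cells, and then over $t$, gives
\eqref{eq:renewal}.

Raise \eqref{eq:renewal} to the power $\gamma$, use subadditivity of
$x\mapsto x^\gamma$, and take expectations. The two factors on the right are
independent. Writing $m(s)=\E Z^{(i)}(s,b)^\gamma$, we obtain
\[
m(s)\leq2\Lambda\Bigl(1+\sum_{t=s+L}^{b-1}e^{-c_0\gamma\kappa(s,t)/4}m(t)\Bigr).
\]
Every $t$ in the sum satisfies $\kappa(s,t)\geq\kappa(t-L,t)>K$. By \eqref{eq:sum}
and \eqref{eq:K},
\[
\sum_{t=s+L}^{b-1}e^{-c_0\gamma\kappa(s,t)/4}\lesssim_\gamma e^{-c_0\gamma K/8}\log n
\leq\frac1{\Lambda\log n}.
\]
For large $n$ this sum is at most $1/(4\Lambda)$. Downward induction on $s$ now
gives $m(s)\leq4\Lambda$.
\end{proof}

We apply the proposition twice. The first application improves Lemma
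\ref{lem:subexp}.

\begin{cor}\label{cor:stretched}
There is a $\gamma\in(0,1/3]$ such that $\log\Lambda^{(3)}(n)\leq n^{1/5}$ for all
large $n$.
\end{cor}

\begin{proof}
Let $K=16\eta L/c_0$. Fix $\eta$ so small that, by Lemma \ref{lem:resonant}, an
interval of length $n$ contains at most $n^{1/6}$ times that are
$(K,L)$-resonant. Take $\gamma$ from Lemma \ref{lem:subexp}. Then
$\Lambda=\Lambda^{(4)}(L)\lesssim e^{\gamma\eta L}$, so \eqref{eq:K} holds for
large $n$. Cut a window of length at most $n$ at $t$ and at $t+1$, for every
resonant $t$. By \eqref{eq:submult}, independence and Proposition
\ref{prop:renewal},
\[
\Lambda^{(3)}(n)\leq(4p\Lambda)^{n^{1/6}+1}\leq\exp(n^{1/5}).\qedhere
\]
\end{proof}

This value of $\gamma$ is fixed from now on.

\subsection{From partition functions to deficits}

Recall that $M(n)=\exp((\log n)^{1/3})$. In the next proof we localize an $L^1$
norm by discarding the early digits. A similar localization is used in
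\cite{ARW,JS1}.

\begin{prop}\label{prop:thin}
For all large $n$ and all $s\geq0$,
\[
\sum_{t=s}^{s+n}\bigl(\E\,d_{X_s^\theta}(t)\bigr)^{1/2}\leq M(n).
\]
\end{prop}

\begin{proof}
We first estimate a single deficit. Let $0\leq a\leq t$ be integers, let
$Y=X_a^\theta$, and let $p^{-t-1}\leq\sigma\leq p^{-t}$. The variable $Y$ takes
values in an interval of length $O(p^{-a})$. Points at distance more than $p^{-a}$
from this interval contribute $O(p^{a-t})$ to $\|\sigma u_\sigma'\|_1$. On the
remaining set we use the Cauchy--Schwarz inequality and Plancherel's theorem.
Averaging over the erasures, with the types $\omega$ fixed, we get
\[
\E(\Psi_Y(t)\,|\,\omega)\lesssim p^{2(a-t)}+p^{-a}\int\psi(p^{-t}\xi)W^{(1)}_{(a,t]}(\xi)\,d\xi,
\qquad\psi(x)=x^2e^{-x^2/p^2}.
\]
The range $|\xi|\leq p^a$ contributes $O(p^{2(a-t)})$. For $k\geq a$, the set
$p^k\leq|\xi|\leq p^{k+1}$ is covered by $O(p^{(k-t)_+})$ of the $t$-cells, and on
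it $E_{(a,t]}\geq\kappa(a,k)-C(k-t)_+$. By \eqref{eq:cool} and the decay of $\psi$,
\[
\E(\Psi_Y(t)\,|\,\omega)\lesssim Z^{(2)}(a,t)\sum_{k\geq a}p^{-|k-t|}e^{-c_0\kappa(a,k)}.
\]
The term $k=a$ has absorbed $p^{2(a-t)}$, since $\kappa(a,a)=0$. Lemma
\ref{lem:deficit} gives $d_Y(t)\lesssim\Psi_Y(t)^\gamma$, so by Jensen's inequality
\begin{equation}\label{eq:single}
\E\,d_{X_a^\theta}(t)\lesssim\E Z^{(2)}(a,t)^\gamma\sum_{k\geq a}p^{-\gamma|k-t|}e^{-c_0\gamma\kappa(a,k)}.
\end{equation}

Now take $K=(\log n)^{1/4}$. By Corollary \ref{cor:stretched} we have
$\Lambda=\Lambda^{(3)}(L)\leq\exp(L^{1/5})$, so \eqref{eq:K} holds. For
$t\in[s,s+n]$, let $a(t)$ be the least integer $a\in[s,t]$ such that $[a,t)$
contains no $(K,L)$-resonant time. By Lemma \ref{lem:resonant}, $a(t)$ takes at
most $\exp(CK\log\log n)$ values.

If $a(t)=a$, then $\E\,d_{X_s^\theta}(t)\leq\E\,d_{X_a^\theta}(t)$, and Proposition
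\ref{prop:renewal} gives $\E Z^{(2)}(a,t)^\gamma\leq4\Lambda$. Hence
\eqref{eq:single} and \eqref{eq:sum} yield
\[
\sum_{t\,:\,a(t)=a}\bigl(\E\,d_{X_s^\theta}(t)\bigr)^{1/2}
\lesssim\Lambda\sum_{t=a}^{a+n}\sum_{k\geq a}p^{-\gamma|k-t|/2}e^{-c_0\gamma\kappa(a,k)/2}
\lesssim\Lambda\log n.
\]
The sum over all values of $a$ is at most $\exp(CK\log\log n)\leq M(n)$.
\end{proof}

\section{Removing the remaining scales}\label{sec:entropy}

From now on $r$ is Diophantine. Let $U_v$ be independent copies of the test
digit. Given a random variable $Y$ and an integer $n$, define the
\emph{influence} of a site by
\[
\iota(v)=h_n(Y+\lambda_vU_v)-h_n(Y)\geq0,
\]
and write $\iota(I)=\sum_{v\in I}\iota(v)$. In the next two subsections $Y$ is
arbitrary, and ``large'' does not depend on $Y$.

\subsection{A deficit forces influence at earlier times}

\begin{lem}\label{lem:kill}
There is a constant $C_2$ with the following property. Let $n$ be large and
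$G=\lceil(\log n)^{C_2}\rceil$. If $t,\ell$ are integers with $n/2\leq t<n$ and
$n^{1/2}\leq\ell\leq n^{3/4}$, then
\[
\sum_{|t'-t|\leq\ell,\ t'<n}d_Y(t')\leq\iota\bigl((t-G\ell,t-3\ell]\bigr)+\frac1n.
\]
\end{lem}

\begin{proof}
Put $I=(t-G\ell,t-3\ell]$ and $V=\sum_{v\in I}\lambda_vU_v$. We claim that the
characteristic function of $V$ vanishes when
\begin{equation}\label{eq:gap}
\tfrac12p^{t-2\ell}\leq|\xi|\leq p^{t+2\ell+1}.
\end{equation}
If it does not vanish at some $\xi>0$ in this range, then
$\|\lambda_v\xi\|\leq\eta_0$ for all $v\in I$. Lemma \ref{lem:expand}, in both
bases, gives
\[
r\,\frac AB\,p^{t-3\ell}q^{-b}=1+O\bigl(p^{-(G-2)\ell}\bigr),
\]
with integers $1\leq A,B\leq p^{6\ell}$ and $b=O(n)$. The left hand side is not
$1$. This is clear if $r$ is irrational. If $r$ is rational it follows from
\eqref{eq:height}, because $t-3\ell\geq n/4$ and $\ell\leq n^{3/4}$. By Definition
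\ref{def:dioph}, the left hand side therefore differs from $1$ by at least
$\exp(-C(\log n)^C\ell)$. For large $C_2$ this is a contradiction, and the claim
follows.

Let $|t'-t|\leq\ell$ and $p^{-t'-1}\leq\sigma\leq p^{-t'}$. Let $g_\sigma$ be the
density of $\sigma\mathcal N$, and put $\zeta=\sigma g_\sigma'$. Choose a Schwartz
function $\phi$ whose Fourier transform equals $1$ on $[-\frac12,\frac12]$ and
vanishes outside $[-1,1]$, and write $\phi_a(x)=a\phi(ax)$. With
$a=p^{-\ell}/\sigma$ and $a'=p^\ell/\sigma$, the Fourier transform of
$\phi_{a'}-\phi_a$ is supported in the range \eqref{eq:gap}. So the density
$u_\sigma$ of $V+\sigma\mathcal N$ satisfies
\[
\|\sigma u_\sigma'\|_1\leq\|\zeta*\phi_a\|_1+\|\zeta-\zeta*\phi_{a'}\|_1
\lesssim\sigma a+\frac1{\sigma a'}=2p^{-\ell}.
\]
By Lemma \ref{lem:deficit}, $d_V(t')\lesssim p^{-2\ell/3}$.

The sum in the statement equals $h_{t_1}(Y)-h_{t_2}(Y)$, where $t_1=t-\ell$ and
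$t_2=\min\{t+\ell+1,n\}$. This is at most
\[
\bigl(h_{t_1}(Y+V)-h_{t_2}(Y+V)\bigr)+\bigl(h_{t_2}(Y+V)-h_{t_2}(Y)\bigr).
\]
By \eqref{eq:mono}, the first difference is at most
$\sum_{t_1\leq t'<t_2}d_V(t')\leq1/n$, and the second is at most
$h_n(Y+V)-h_n(Y)$. Adding the summands of $V$ one at a time and using
\eqref{eq:submod}, we bound the latter by $\iota(I)$.
\end{proof}

\subsection{The total influence}

We now use Lemma \ref{lem:kill} for many values of $\ell$ at once. A window may
contain other times with a deficit, and its influence may be due to them. This
limits the gain, and it is the reason we needed the deficit to lie on so few
scales.

\begin{prop}\label{prop:influence}
Let $n$ be large, $M=M(n)$ and $R=(\log n)^{1/2}$. Let $\mathcal A$ be a set of at
most $M^3$ integers in $[n/2,n)$, and put $\Delta=\sum_{t\in\mathcal A}d_Y(t)$.
Then
\[
\iota\bigl((n/4,n]\bigr)\geq R\,(\Delta-1/M).
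\]
\end{prop}

\begin{proof}
Let $d$ be the measure on $\R$ with mass $d_Y(t)$ at each $t\in\mathcal A$. Regard
$\iota$ as the measure to which each site $v\in(n/4,n]$ contributes mass
$\iota(v)$ at $\tau_v$. If the proposition fails, then $\Delta>1/M$ and
$\iota(\R)<R\Delta$.

Write $B(t,\rho)=[t-\rho,t+\rho]$. Consider the $t\in\mathcal A$ for which
$\iota(B(t,\rho))>8R\,d(B(t,\rho))$ for some $\rho>0$. They can be covered by
intervals with this property, with multiplicity at most two, so their $d$-measure
is at most $2\iota(\R)/(8R)<\Delta/4$. The atoms of $d$ smaller than
$\Delta/(4M^3)$ also have total mass at most $\Delta/4$. Hence there is a
$t\in\mathcal A$ with
\[
d(\{t\})\geq\frac{\Delta}{4M^3}\geq\frac2n,\qquad
\iota(B(t,\rho))\leq8R\,d(B(t,\rho))\quad\text{for all }\rho>0.
\]

Let $m=\lfloor\log n/(5\log G)\rfloor$. For $0\leq j\leq m$ put
$\ell_j=\lceil n^{1/2}\rceil G^j$ and $a_j=\iota(B(t,\ell_j))$. For $j<m$, the
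window $(t-G\ell_j,t-3\ell_j]$ lies in $(n/4,n]$ and in
$B(t,\ell_{j+1})\setminus B(t,\ell_j)$. By Lemma \ref{lem:kill},
\[
a_{j+1}-a_j\geq d(B(t,\ell_j))-\frac1n\geq\frac12d(B(t,\ell_j))
\geq\max\Bigl\{\frac{a_j}{16R},\frac{\Delta}{8M^3}\Bigr\}.
\]
Therefore
\[
R\Delta>a_m\geq\Bigl(1+\frac1{16R}\Bigr)^{m-1}\frac{\Delta}{8M^3}.
\]
This gives $m/R\lesssim(\log n)^{1/3}$. But
$m/R\gtrsim(\log n)^{1/2}/\log\log n$, a contradiction for large $n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:main-proof}

We prove a quantitative statement, which will also give Theorem \ref{thm:slices}.

\begin{prop}\label{prop:tail}
For all large $s$, the variable $X_s$ has a density, and
$h(p^sX_s)\geq-C\,M(4s)$.
\end{prop}

A density with bounded support and finite entropy lies in $L\log L$. Since
$\mu*S_r\nu$ is a finite convex combination of translates of the law of $X_s$,
the proposition implies Theorem \ref{thm:main}.

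\begin{proof}
Let $k_0$ be the least integer with $2^{k_0-1}\geq s$, so that $2^{k_0}\leq4s$. For
$k\geq k_0$ define an erasure profile by
\[
\vartheta^k_v=\theta-\frac\theta2\,\#\{j\in\Z\,:\,k_0<j\leq k,\ 2^{j-2}<\tau_v\leq2^j\}.
\]
Each site is counted at most twice, so $0\leq\vartheta_v^k\leq\theta$. Put
\[
H_k=\E\,h_{2^k}\bigl(X_s^{\vartheta^k}\bigr).
\]
The profile $\vartheta^{k_0}$ is the constant $\theta$, and
$h_s(X_s^\theta)\geq h(p^{-s}\mathcal N)\geq-s\log p$. Since deficits are bounded,
Proposition \ref{prop:thin} gives
\begin{equation}\label{eq:start}
H_{k_0}\geq-s\log p-C\,M(4s).
\end{equation}

Fix $k>k_0$, and let $n=2^k$, $M=M(n)$ and $R=(\log n)^{1/2}$. Note that
$n/4\geq s$. For $n/2\leq t<n$ let $\delta(t)=\E\,d_{X^\theta_{n/4}}(t)$, and let
$\mathcal A$ be the set of such $t$ with $\delta(t)\geq M^{-4}$. This set does not
depend on the environment. Proposition \ref{prop:thin} gives
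$\sum\delta(t)^{1/2}\leq M$, and hence
\begin{equation}\label{eq:A}
|\mathcal A|\leq M^3,\qquad\sum_{t\notin\mathcal A}\delta(t)\leq\frac1M,\qquad
\sum_t\delta(t)\lesssim M.
\end{equation}

We pass continuously from $\vartheta^{k-1}$ to $\vartheta^k$. For
$0\leq y\leq\theta/2$, lower $\vartheta^{k-1}$ by $y$ at the sites in $(n/4,n]$. Let
$Y$ be $X_s$ with erasures according to this profile, and let $F(y)=\E\,h_n(Y)$.
Then $F(\theta/2)=H_k$. By monotonicity in the profile and in $s$,
\[
\E\,h_{n/2}(Y)\geq H_{k-1},\qquad\E\,d_Y(t)\leq\delta(t)\quad(n/2\leq t<n).
\]
The first inequality is an equality at $y=0$. With \eqref{eq:A}, it follows that
$H_{k-1}-F(0)\lesssim M$ and that
\begin{equation}\label{eq:Delta}
\E\sum_{t\in\mathcal A}d_Y(t)\geq H_{k-1}-F(y)-\frac1M.
\end{equation}

Let $Y^v$ be $Y$ with the site $v$ erased. The expected entropy is affine in each
erasure probability. So, as in the Margulis--Russo formula \cite{Ru},
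\[
F'(y)=\sum_{v\in(n/4,n]}\E\bigl(h_n(Y^v+\lambda_vD_v)-h_n(Y^v)\bigr).
\]
There are only finitely many conditional digit laws. Thus Lemma
\ref{lem:compare} and \eqref{eq:submod} give, in every environment,
\[
h_n(Y^v+\lambda_vD_v)-h_n(Y^v)\gtrsim h_n(Y^v+\lambda_vU_v)-h_n(Y^v)\geq\iota(v),
\]
where $\iota$ is the influence for $Y$. Apply Proposition \ref{prop:influence} in
each environment, take expectations, and use \eqref{eq:Delta}. We obtain
\[
F'(y)\geq cR\Bigl(H_{k-1}-F(y)-\frac2M\Bigr).
\]
Hence $e^{cRy}(H_{k-1}-F(y)-2/M)$ is non-increasing, and
\[
H_{k-1}-H_k\leq\frac2M+CMe^{-cR\theta/2}.
\]
Here $\log M=(k\log2)^{1/3}$ and $R=(k\log2)^{1/2}$, so the right hand side is
summable in $k$. Together with \eqref{eq:start}, this shows that
$H_k\geq-s\log p-C\,M(4s)$ for all $k\geq k_0$.

Finally, $h_{2^k}(X_s)\geq H_k$, because entropy does not decrease when we restore
the erased digits or drop the conditioning on types. So $h_t(X_s)$ is bounded
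below by $-s\log p-C\,M(4s)$ for all $t$, which proves the proposition.
\end{proof}

\subsection{Slices and sumsets}\label{sub:slices}

\begin{proof}[Proof of Theorem \ref{thm:slices}]
Let $(x,y)$ be a random point with law $\mu\times\nu$, let $z=x+ry$, and let $f$ be
the density of $z$. For large $s$, let $\mathcal R_s$ be the rectangle containing
$(x,y)$ that is determined by the digits up to time $s$. Its sides are comparable
to $p^{-s}$. Let $f_s$ be the density of $p^sX_s$. By Bayes' formula, the
conditional measure $m_z$ on $\pi_r^{-1}(z)$ almost surely satisfies
\[
m_z(\mathcal R_s)=(\mu\times\nu)(\mathcal R_s)\,\frac{p^sf_s(p^sX_s)}{f(z)}.
\]
By the law of large numbers,
$(\mu\times\nu)(\mathcal R_s)=p^{-s(\dim\mu+\dim\nu+o(1))}$ almost surely.

The $f_s$ are supported in a fixed bounded interval, so Proposition
\ref{prop:tail} shows that $|\log f_s(p^sX_s)|$ has mean $O(M(4s))=s^{o(1)}$. By
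Markov's inequality and the Borel--Cantelli lemma, $\log f_s(p^sX_s)=o(s)$ almost
surely as $s$ runs through the squares. Since $m_z(\mathcal R_s)$ is monotone in
$s$, we conclude that
\[
m_z(\mathcal R_s)=p^{-s(\dim\mu+\dim\nu-1+o(1))}
\]
along all integers $s$.

It remains to replace rectangles by balls. The rectangle $\mathcal R_s$ lies in a
ball of radius $Cp^{-s}$ about $(x,y)$. Conversely, each rectangle of generation
$s$ is within distance $p^{-s}$ of $O(1)$ others. So the points whose ball of
radius $p^{-s}$ has mass greater than $s^2m_z(\mathcal R_s)$ form a set of
$m_z$-measure $O(s^{-2})$. Another application of the Borel--Cantelli lemma
completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sets}]
Take a right-resolving presentation of the shift defining $X$, and a vertex in a
component of maximal entropy. The loops of length $m$ at this vertex carry
distinct words, which can be concatenated freely. For suitable large $m$ they
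define a missing-digit set in base $p^m$, contained in $X$, whose dimension is as
close to $\dim X$ as we wish. The same holds for $Y$. The Bernoulli measure with
uniform digits on a missing-digit set has the dimension of the set. So Theorem
\ref{thm:main} provides an absolutely continuous measure on $X+rY$.

If $X,Y$ are missing-digit sets, apply Theorems \ref{thm:main} and
\ref{thm:slices} to their uniform Bernoulli measures. This gives
$\dim(X\cap(z-rY))\geq\dim X+\dim Y-1$ for a set of $z$ of positive measure. The
opposite inequality holds for almost every $z$ by Marstrand's slicing theorem,
since $\dim(X\times Y)=\dim X+\dim Y$.
\end{proof}

\end{document}
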